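\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{\textbf{Transcendence of the zeros of Hecke eigenforms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{abstract}
We prove that the cuspidal Hecke eigenforms of level one, taken over all weights together, have only finitely many algebraic zeros in the fundamental domain. We also prove that, with a bounded number of exceptions in each weight, every eigenform has only transcendental zeros away from the elliptic points. The proofs use the reduction of Faber polynomials modulo a small split prime, and the action of $p$-adic measures on period polynomials.
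\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a nonzero modular form for $\Gamma=\SL_2(\Z)$ with algebraic Fourier coefficients. The $j$-invariant is algebraic at each zero of $f$, so by Schneider's theorem \cite{Schneider} each zero is either transcendental or a CM point. CM zeros can be forced by the weight at the \emph{elliptic points}, that is, on the orbits of $i$ and $e^{2\pi i/3}$. Kohnen \cite{Kohnen} proved that the Eisenstein series $E_k$ have no other algebraic zeros. His argument depends on the theorem of Rankin and Swinnerton-Dyer \cite{RSD} that the zeros lie on the unit arc, which cannot contain all the conjugates of a non-elliptic CM point. It has since been applied to other forms whose zeros lie on that arc \cite{GunSaha, JSS}.

It is natural to ask whether the same holds for the remaining eigenforms of level one, namely the cusp forms. Their location gives no help, since their zeros become equidistributed in the fundamental domain \cite{Rudnick, HolSound}. We know of no earlier result on this question that applies in all weights.

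Let $H_k$ be the set of normalized cuspidal eigenforms of weight $k$, so that $|H_k|=k/12+O(1)$. Our first theorem shows that only finitely many CM points can occur.

\begin{theorem} \label{FiniteSet}
There is a finite set $\mathcal S$ of CM points such that, for all $k$ and all $f\in H_k$, every algebraic zero of $f$ is $\Gamma$-equivalent to a point of $\mathcal S$. The multiplicities of these zeros are bounded by an absolute constant.
\end{theorem}

\noindent The second theorem gives the exact analogue of Kohnen's result for nearly every eigenform.

\begin{theorem} \label{AlmostAll}
There is an absolute constant $C$ with the following property. For every $k$, and for all but at most $C$ forms $f\in H_k$, every non-elliptic zero of $f$ is transcendental.
\end{theorem}

\noindent We expect that $C=0$ is admissible, but we do not prove this, and we have not computed $C$ or $\mathcal S$. Theorem~\ref{AlmostAll} follows by applying the next result to each non-elliptic point of $\mathcal S$.

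\begin{theorem} \label{OnePoint}
Let $\tau$ be a non-elliptic CM point. Then the number of $f\in H_k$ with $f(\tau)=0$ is bounded independently of $k$.
\end{theorem}

Theorem~\ref{FiniteSet} rests on the fact that, modulo a prime $p$, the zeros of all eigenforms are supersingular apart from at most $p^5$ values of $j$. We compare this with a class number at a small split prime, in the manner of Edixhoven's work on the Andr\'e--Oort conjecture \cite{EdixAO}. To find that prime we use the recent theorem that Dirichlet $L$-functions have no zeros with $\operatorname{Re}s>7/8$ \cite[Theorem 1.1]{QRH}. It enters only through Lemma~\ref{SplitPrime}, and the proof of Theorem~\ref{OnePoint} is independent of it.

For Theorem~\ref{OnePoint}, we encode evaluation at $\tau$ by measures on $\GL_2(\Z_p)$ that act on period polynomials of all weights at once. The numbers involved are partial values of the $p$-adic $L$-functions of Katz \cite{Katz76} and of Bertolini, Darmon and Prasanna \cite{BDP}. Bounding multiplicities by means of torsion Iwasawa modules is an idea of Calegari and Emerton \cite{CalEm}, carried to the weight aspect by Marshall \cite{Marshall} and Fu \cite{Fu}. The main work is to show that the relevant module is torsion. We deduce this from a non-vanishing statement for Taylor coefficients, proved by a linear independence argument of the kind used by Sinnott \cite{Sinnott} and Hida \cite{Hida}.

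\section{The primes two and three} \label{two-three}

Write $k=12D+k'$ with $k'\in\{0,4,6,8,10,14\}$. For $f=\sum a_n(f)q^n\in H_k$ we have
\[ f=\Delta^D E_{k'}F_f(j), \]
where the Faber polynomial $F_f$ is monic of degree $D-1$ and has algebraic integer coefficients. A non-elliptic point $\tau$ is a zero of $f$ exactly when $F_f(j(\tau))=0$. For each prime $p$ we fix an embedding $\overline{\Q}\subset\overline{\Q}_p$, and a bar denotes reduction to $\overline{\mathbb F}_p$.

We first treat a large class of CM points at which there are no exceptions at all.

\begin{proposition} \label{SmallPrimes}
Let $\tau$ be a CM point such that $2$ or $3$ splits in $\Q(\tau)$. Then $f(\tau)\neq 0$ for all $k$ and all $f\in H_k$.
\end{proposition}

\begin{proof}
By results of Serre and Tate (see also \cite{Hatada}), every $f\in H_k$ satisfies
\begin{equation} \label{Delta-cong}
\overline f=\overline\Delta \qquad\text{for } p=2 \text{ and } p=3.
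\end{equation}
For these primes $\overline E_4=\overline E_6=1$, so $j$ reduces to $1/\overline\Delta$ and $\overline F_f(x)=x^{D-1}$. Thus every root of $F_f$ reduces to the supersingular invariant $0$. On the other hand, $\tau$ is not elliptic, and $j(\tau)$ has ordinary reduction at any prime that splits in $\Q(\tau)$.
\end{proof}

For larger primes, ordinary roots do occur. In weight $24$ we have $F_f(x)=x-156\pm12\sqrt{144169}$, and modulo $5$ one of these polynomials has the ordinary root $2$. What remains true is that the number of ordinary roots is bounded.

\section{Bounding the discriminant} \label{discriminant}

Let $p\ge5$ and $\theta=q\,d/dq$. Recall that the filtration of a modular form modulo $p$ is the least weight in which its $q$-expansion occurs. We use the following results of Serre, Swinnerton-Dyer and Tate (see \cite{Serre}, \cite{Joch} and \cite[Theorem 3.4]{EdixWeight}).
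\begin{enumerate}
\item[(a)] Two nonzero forms with the same $q$-expansion differ by a power of the Hasse invariant, which vanishes only at supersingular points.
\item[(b)] The operator $\theta$ raises the weight by $p+1$. If $\theta g=0$, then $p$ divides the filtration of $g$.
\item[(c)] If $f\in H_k$ and $\overline{a_p(f)}\ne0$, then $\overline f$ has filtration at most $p+1$.
\item[(d)] For $f\in H_k$ there are an integer $1\le i\le p-1$ and a form $g\neq0$ modulo $p$ of weight $w\le p+1$, with $k\equiv w+2i \pmod{p-1}$, such that $T_\ell g=\ell^{-i}\,\overline{a_\ell(f)}\,g$ for all primes $\ell\ne p$.
\end{enumerate}
In (d) we may assume that $a_1(g)=1$. Indeed, if $a_1(g)=0$, then the Hecke relations give $\theta g=0$. The filtration of $g$ is even and at most $p+1$, so $g$ is constant by (b). Its eigenvalues are then $\ell^{-1}(1+\ell)$, and after changing $i$ we can replace it by a multiple of $\overline E_{p+1}$.

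\begin{proposition} \label{OrdinaryRoots}
For each prime $p\ge5$ there is a set $Z_p\subset\overline{\mathbb F}_p$ with $|Z_p|\le p^5$ that contains every ordinary root of $\overline F_f$, for all $k$ and all $f\in H_k$. Each such root has multiplicity at most $p^2$.
\end{proposition}

\begin{proof}
Put $N=\sum_{4\le w\le p+1}\dim M_w$, so that $N\le p^2$. If $\overline{a_p(f)}\ne0$, then by (c) the series $\overline f$ is a normalized eigenform of weight at most $p+1$. There are at most $N$ of these. If $\overline{a_p(f)}=0$, then $\overline f=\theta^ig$ with $i$ and $g$ as in (d). This series is determined by $i$, $w$ and the eigenvalues of $g$, which leaves at most $(p-1)N$ possibilities.

Hence the series $\overline f$ range over a set of at most $p^3$ elements, each of filtration at most $p^2+p$. By (a), at an ordinary point $\overline f$ vanishes to the same order as the form of least weight with the same $q$-expansion. The valence formula for that form shows that $\overline F_f$ has at most $(p^2+p)/12$ ordinary roots, counted with multiplicity, and that they depend only on the series $\overline f$.
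\end{proof}

\begin{lemma} \label{SplitPrime}
For every negative discriminant $d$ there is a prime $5\le p\ll(\log|d|)^8$ with $\left(\frac dp\right)=1$.
\end{lemma}

\begin{proof}
Let $\chi$ be the primitive character of $\Q(\sqrt d)$. Fix a smooth nonzero function $\phi\ge0$ supported in $[1,2]$, with Mellin transform $\widetilde\phi$. By \cite{QRH}, the nontrivial zeros $\rho$ of $L(s,\chi)$ have real part at most $7/8$, and $O(\log(|d|(|T|+2)))$ of them satisfy $|\operatorname{Im}\rho-T|\le1$. For $x\ge5$, the explicit formula therefore gives
\[ \sum_n\Lambda(n)\chi(n)\phi(n/x)=-\sum_\rho\widetilde\phi(\rho)x^\rho+O(\log|d|)\ll x^{7/8}\log|d|. \]
Take $x=B(\log|d|)^8$ with $B$ a large constant. By the prime number theorem,
\[ \sum_n\Lambda(n)(1+\chi(n))\phi(n/x)\gg x. \]
Higher prime powers and primes dividing $d$ contribute $O(\sqrt x+\log|d|)$. So some prime $p\in[x,2x]$ has $p\nmid d$ and $\chi(p)=1$.
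\end{proof}

\begin{proof}[Proof of Theorem~\ref{FiniteSet}]
Let $\tau$ be a non-elliptic algebraic zero of $f\in H_k$. It is a CM point, say of discriminant $d$, and $j(\tau)$ has $h(d)$ conjugates. Choose $p$ as in Lemma~\ref{SplitPrime}. By Deuring's theory \cite[Chapter 13]{Lang}, these conjugates reduce to distinct ordinary invariants. Each conjugate $j(\tau)^\sigma$ is a root of $F_{f^\sigma}$, and $f^\sigma\in H_k$. Proposition~\ref{OrdinaryRoots} now gives
\[ h(d)\le p^5\ll(\log|d|)^{40}. \]
Siegel's bound $h(d)\gg|d|^{1/3}$ leaves finitely many $d$, and hence finitely many orbits of points $\tau$. To bound the multiplicities, fix one prime $p\ge5$ with $\left(\frac dp\right)=1$ for each of these $d$ and for $d=-3,-4$, and apply the second assertion of Proposition~\ref{OrdinaryRoots}.
\end{proof}

\section{Taylor coefficients along progressions} \label{taylor}

For even $k\ge4$, let $H_k^+$ consist of $H_k$ and the Eisenstein series, normalized so that $a_1=1$. Let $\partial^mf$ be the $m$-th Maass--Shimura derivative of $f$. Its value at $\tau$ is essentially a Taylor coefficient, since \cite[\S5.1]{Zagier}
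\begin{equation} \label{expansion}
(1-t)^{-k}f\left(\frac{\tau-\bar\tau t}{1-t}\right)=\sum_{m\ge0}\partial^mf(\tau)\frac{(-4\pi t\operatorname{Im}\tau)^m}{m!}.
\end{equation}
The aim of this section is the following result.

\begin{proposition} \label{Progressions}
Let $f\in H_k^+$ and let $\tau$ be non-elliptic. Then every residue class $a \bmod M$ contains an integer $m\ge0$ with $\partial^mf(\tau)\neq0$.
\end{proposition}

We need two lemmas. For a prime $\ell$, put $\lambda_\ell=\ell^{1-k/2}a_\ell(f)$.

\begin{lemma} \label{Eigenvalues}
For $f\in H_k^+$ we have $\lambda_2\notin\{0,\pm1\}$, $\lambda_3\ne\pm1$, and $\lambda_\ell\ne\pm(\ell+1)$ for all $\ell$.
\end{lemma}

\begin{proof}
For the Eisenstein series, $\lambda_\ell>\ell+1$. Let $f$ be cuspidal. Deligne's bound gives $|\lambda_\ell|\le2\sqrt\ell<\ell+1$. By \eqref{Delta-cong}, $a_2(f)$ is not a $3$-adic unit and $a_3(f)$ is not a $2$-adic unit, so $\lambda_2,\lambda_3\ne\pm1$. Finally, apply (d) with $p=7$. There are no cusp forms of weight at most $8$, so $a_2(f)$ reduces to $2^i(1+2^{w-1})$. This is nonzero, as $-1$ is not a power of $2$ modulo $7$.
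\end{proof}

Normalize the slash operator by the factor $\det^{k/2}$, so that it defines an action of $\PGL_2^+(\R)=\PSL_2(\R)$.

\begin{lemma} \label{Translates}
Let $A\subset\PGL_2^+(\Q)$ be a finite cyclic group that meets $\PSL_2(\Z)$ trivially. For $f\in H_k^+$, the forms $f|\gamma$ with $\gamma\in A$ are linearly independent.
\end{lemma}

\begin{proof}
Let $X_\ell$ be the set of vertices of the tree of $\PGL_2(\Q_\ell)$, with base vertex $o_\ell$ and adjacency operator $N_\ell$. Put
\[ \Pi_\ell=\C[X_\ell]/(N_\ell-\lambda_\ell)\C[X_\ell]. \]
Since $\lambda_\ell\ne\pm(\ell+1)$, this is an irreducible unramified principal series representation \cite{Kato}. The adelic lift of $f$ therefore generates the restricted tensor product $\Pi=\bigotimes_\ell\Pi_\ell$ under the finite adeles. The vector $\bigotimes_\ell\gamma^{-1}o_\ell$, restricted to $\GL_2^+(\R)$, corresponds to $f|\gamma$.

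This restriction is injective on $\Pi$. Indeed, if $\varphi$ has level $n$ and restricts to zero, then strong approximation gives $\sum_{\chi\bmod n}\varphi\cdot(\chi\circ\det)=0$. The twists $\Pi\otimes\chi$ with $\chi\ne1$ are irreducible and ramified, so none is isomorphic to $\Pi$, and $\varphi=0$.

We must thus show that the vectors $\bigotimes_\ell\gamma o_\ell$, for $\gamma\in A$, are independent. We use induction on $|A|\in\{1,2,3,4,6\}$. For $A\ne1$ it is enough to find $\ell$ such that the orbit $Y=Ao_\ell$ has more than one element and is independent in $\Pi_\ell$. Any relation then splits into relations on the cosets of the stabilizer of $o_\ell$, which is a proper subgroup.

If $Y$ is dependent, there is a nonzero finitely supported function $\phi$ on $X_\ell$ such that $\psi=(N_\ell-\lambda_\ell)\phi$ is supported on $Y$. We rule this out in two cases.

\medskip

\noindent\textbf{Order 2 or 3.} Since $A\not\subset\PSL_2(\Z)$, we can choose $\ell$ such that $A$ moves $o_\ell$. If $\phi$ is supported at one vertex, then $\psi$ is nonzero at its $\ell+1$ neighbors, and also at the vertex itself when $\ell=2$, because $\lambda_2\ne0$. Otherwise, take two vertices of the support of $\phi$ at maximal distance. Each has $\ell$ neighbors pointing away from the other, and $\psi$ is nonzero at all of them. In both cases the support of $\psi$ has at least four elements, whereas $|Y|\le3$.

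\medskip

\noindent\textbf{Order 4 or 6.} Take $\ell=|A|/2$. A generator of $A$ is represented by a matrix $\varpi$ with $\varpi^2-\ell\varpi+\ell=0$. We may identify $\Q_\ell^2$ with the ramified quadratic field $\Q_\ell(\varpi)$, whose ring of integers is $\Z_\ell[\varpi]$. Then $\varpi$ interchanges the adjacent vertices $v,v'$ given by $\Z_\ell[\varpi]$ and $\varpi\Z_\ell[\varpi]$, and in particular it moves $o_\ell$. A lattice class fixed by $\varpi^2=\ell(\varpi-1)$ consists of $\Z_\ell[\varpi]$-modules, so $\varpi^2$ fixes only $v$ and $v'$.

On each side of the edge $\{v,v'\}$, the points of $Y$ form one orbit of $\varpi^2$, of size at most $\ell$. Take a vertex $v_1$ of the support of $\phi$ as far as possible from this edge. Its $\ell$ outer neighbors lie in the support of $\psi$, so they form one of these orbits. Hence $\varpi^2$ fixes $v_1$, and $v_1\in\{v,v'\}$. It follows that $\phi$ is supported on $\{v,v'\}$ and that $v,v'\notin Y$. The equations $\psi(v)=\psi(v')=0$ read
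\[ \phi(v')=\lambda_\ell\phi(v),\qquad \phi(v)=\lambda_\ell\phi(v'). \]
They force $\lambda_\ell^2=1$, contrary to Lemma~\ref{Eigenvalues}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Progressions}]
For $\zeta\in\mu_M$, let $\gamma_\zeta\in\PSL_2(\R)$ be the rotation about $\tau$ given by $t\mapsto\zeta t$. If $T(t)$ denotes the series \eqref{expansion}, then the corresponding series for $f|\gamma_\zeta$ is $\zeta^{k/2}T(\zeta t)$. So, if the proposition fails,
\[ \sum_{\zeta\in\mu_M}\zeta^{-a-k/2}f|\gamma_\zeta=0. \]
Let $\Phi$ be the part of this sum over the subgroup of those $\zeta$ with $\gamma_\zeta\in\PGL_2^+(\Q)$. As $\tau$ is not elliptic, Lemma~\ref{Translates} shows that $\Phi\ne0$. Grouping the terms by cosets, we obtain
\begin{equation} \label{cosets}
\sum_{i=1}^rc_i\,\Phi|\gamma_i=0,
\end{equation}
where $c_i\ne0$ and $\gamma_i\gamma_{i'}^{-1}\notin\PGL_2^+(\Q)$ for $i\ne i'$.

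Under this last condition, Pila's theorem \cite{Pila} states that the $3r$ functions $j(\gamma_iz)$, $j'(\gamma_iz)$, $j''(\gamma_iz)$ are algebraically independent over $\C(z)$. But $\Phi$ is modular for a congruence subgroup, so $\Phi/(j')^{k/2}$ is a nonzero algebraic function of $j$. Thus \eqref{cosets} is a nontrivial linear relation among the functions $j'(\gamma_iz)^{k/2}$, with coefficients algebraic over $\C(z,j(\gamma_1z),\dots,j(\gamma_rz))$. This is a contradiction.
\end{proof}

\section{Measures acting on polynomials} \label{measures}

Fix a prime $p\ge5$. Put $G=\GL_2(\Z_p)$ and $G_1=1+pM_2(\Z_p)$, and let
\[ \cR=\Z_p[[G]],\qquad \cR_1=\Z_p[[G_1]] \]
be the compact rings of $\Z_p$-valued measures on these groups. Let $V_w$ be the space of homogeneous polynomials of degree $w\ge0$ in $\overline\Q_p[X,Y]$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we set $P|g=P(aX+bY,cX+dY)$. Integration extends this to a continuous right action of $\cR$.

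\begin{lemma} \label{Faithful}
A nonzero element of $\cR$ acts as a nonzero operator on some $V_w$.
\end{lemma}

\begin{proof}
Let $L=\Q_p(\alpha)$ be a quadratic extension. The map $g\mapsto(a\alpha+b,c\alpha+d)$ from $G$ to $L^2$ is injective. Hence the functions $g\mapsto P(a\alpha+b,c\alpha+d)$, for $P\in L[X,Y]$, form an algebra that separates the points of $G$. By Kaplansky's version of the Stone--Weierstrass theorem \cite{Kap}, it is dense in $C(G,L)$. A measure that kills every $V_w$ vanishes on this algebra, and so is zero.
\end{proof}

For $G_1\cap\SL_2(\Z_p)$ in place of $G_1$, the next proposition is due to Fu \cite{Fu}. We need to allow the center to act. The use of compactness in the weight follows Fu, and we finish with a Wronskian argument.

\begin{proposition} \label{Kernel}
Let $0\ne\delta\in\cR_1$. Then the dimension of the kernel of $\delta$ on $V_w$ is bounded independently of $w$.
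\end{proposition}

\begin{proof}
Identify $P\in V_w$ with $P(x,1)$, and let $|\cdot|$ be the Gauss norm. For $g\in G_1$ we have
\[ h_g(x):=\frac{ax+b}{cx+d}-x\in p\Z_p\langle x\rangle,\qquad (cx+d)^s=\sum_{n\ge0}\binom sn(cx+d-1)^n\in\Z_p\langle x,s\rangle. \]
By Taylor's formula,
\[ P|\delta=\sum_{j\ge0}B_j(x,w)P^{(j)}(x),\qquad B_j(x,s)=\int_{G_1}(cx+d)^s\,\frac{h_g(x)^j}{j!}\,d\delta(g). \]
Here $|B_j|\le|p^j/j!|\to0$, and by Lemma~\ref{Faithful} the $B_j$ are not all zero.

\medskip

\noindent\textbf{A uniform order.} Expand all the $B_j$ in powers of $x$. Their coefficients generate a nonzero ideal of the principal ideal domain $\Q_p\langle s\rangle$. A generator has finitely many zeros, and we may ignore those values of $w$. After dividing by it, we may assume that the continuous function $s\mapsto\max_j|B_j(\cdot,s)|$ is positive on $\Z_p$. By compactness it is bounded below. So there is an integer $J$, independent of $w$, such that the largest index $r$ at which $|B_j(\cdot,w)|$ is maximal satisfies $r\le J$.

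Let $F$ be the fraction field of $\Q_p\langle x\rangle$, on which $|u'|\le|u|$. The kernel of $\delta$ is then defined by an equation $\sum_jb_jP^{(j)}=0$ with $b_j\in F$ and
\[ b_r=1,\qquad |b_j|\le1\ \text{ for } j<r,\qquad |b_j|<1\ \text{ for } j>r. \]

\medskip

\noindent\textbf{Counting solutions.} We claim that the kernel has dimension at most $r$. If not, it contains linearly independent $P_0,\dots,P_r\in\Q_p[x]$. Put $v_j=(P_0^{(j)},\dots,P_r^{(j)})$, which is zero for $j>w$. The Wronskian is nonzero, so $v_0,\dots,v_r$ is a basis of $F^{r+1}$. Let $t_j$ be the coefficient of $v_r$ when $v_j$ is written in this basis. Then $t_j=0$ for $j<r$, and $t_r=1$.

Let $r+n$ be the least index at which $|t_j|$ is maximal. Differentiating the relation $\sum_jb_jv_j=0$ exactly $n$ times and taking the coefficient of $v_r$, we get
\[ \sum_j\sum_{i=0}^n\binom ni b_j^{(n-i)}t_{j+i}=0. \]
The term $(j,i)=(r,n)$ is $t_{r+n}$. The terms with $j>r$ have smaller norm because $|b_j|<1$, and the remaining terms have smaller norm because $j+i<r+n$. This is impossible.
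\end{proof}

\begin{lemma} \label{Dichotomy}
Let $I$ be a right ideal of $\cR$ with $I\cap\cR_1=0$. Then $yI=0$ for some nonzero $y\in\cR$.
\end{lemma}

\begin{proof}
The ring $\cR_1$ is a Noetherian domain \cite[Chapter 7]{DDMS}, so it has a skew field of fractions $\mathcal F$. The finitely generated right $\cR_1$-module $\cR/I$ contains $\cR_1$, and hence admits a nonzero linear map to $\mathcal F$. Clearing denominators on the left, we obtain a nonzero right $\cR_1$-linear map $\phi:\cR\to\cR_1$ that vanishes on $I$.

Write $\cR=\bigoplus_gg\cR_1$, where $g$ runs over representatives of $G/G_1$, and let $\pr:\cR\to\cR_1$ be restriction of measures to $G_1$. For $y=\sum_g\phi(g)g^{-1}$ we have $\phi(z)=\pr(yz)$ for all $z\in\cR$, so $y\ne0$. If $z\in I$, then $\pr(yzg)=\phi(zg)=0$ for all $g\in G$, and therefore $yz=0$.
\end{proof}

\section{Counting the eigenforms that vanish at a point} \label{counting}

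Let $\tau$ be a non-elliptic CM point, and let $E$ be an elliptic curve with invariant $j(\tau)$ over the ring class field $K=\Q(\tau,j(\tau))$. Choose a prime $p\ge5$ that splits completely in $K$, does not divide the discriminant of $\tau$, and above which $E$ has good reduction. Then $K\subset\Q_p$, and $E$ is the canonical lift of its ordinary reduction.

\subsection{Values at the CM point}

We recall what we need from Katz's theory \cite{Katz76, Katz78}. Let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. The generalized $p$-adic modular functions of level one form a closed saturated subring $\mathbb V\subset\Z_p[[q]]$. It contains the classical forms with coefficients in $\Z_p$, and it is stable under $\theta$ and under $V:g(q)\mapsto g(q^p)$. Evaluation at $E$, with a trivialization of its formal group, is a continuous homomorphism $\xi:\mathbb V\to\mathcal O$, which we extend $\overline\Q_p$-linearly with values in $\C_p$.

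There are $\Omega\in\C^\times$, $\Omega_p\in\mathcal O^\times$ and $u\in\Z_p^\times$ such that, for $g\in M_k$ with rational coefficients and $m,r\ge0$,
\begin{equation} \label{Katz}
\frac{\xi(\theta^mg)}{\Omega_p^{k+2m}}=\frac{\partial^mg(\tau)}{\Omega^{k+2m}}\in K,\qquad \xi(V^r\theta^mg)=u^{r(k+2m)}\xi(\theta^mg).
\end{equation}
The first formula is Katz's comparison of the two differential operators at an ordinary CM point. The second holds because the quotient of $E$ by its canonical subgroup is isomorphic to $E$, so that $V$ only rescales the trivialization.

Define
\[ L_m(g)=\xi\Big(\sum_{p\nmid n}n^ma_n(g)q^n\Big). \]
The series in parentheses is $\theta^m(g-VT_pg+p^{k-1}V^2g)$, and $\theta V=pV\theta$. So \eqref{Katz} shows that
\begin{equation} \label{rational}
L_m(g)\in\Omega_p^{k+2m}\Q_p
\end{equation}
when $g$ has rational coefficients, and that for $f\in H_k^+$
\begin{equation} \label{Euler}
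L_m(f)=\left(1-p^mu^{k+2m}a_p(f)+p^{k-1+2m}u^{2k+4m}\right)\Omega_p^{k+2m}\,\frac{\partial^mf(\tau)}{\Omega^{k+2m}}.
\end{equation}
In particular, $L_0(f)=0$ whenever $f(\tau)=0$.

\begin{lemma} \label{GoodTwist}
For every even $k\ge4$ and every $r\ge0$, there is a positive multiple $m$ of $(p-1)p^r$ such that $L_m(f)\ne0$ for all $f\in H_k^+$.
\end{lemma}

\begin{proof}
Consider the class of $(p-1)p^r$ modulo $(p-1)p^{r+1}$, which does not contain $0$, and let $f\in H_k^+$. By Proposition~\ref{Progressions}, this class contains some $m\ge1$ with $\partial^mf(\tau)\ne0$. The first factor in \eqref{Euler} is then a $p$-adic unit, so $L_m(f)\ne0$.

If $m'\equiv m\pmod{(p-1)p^s}$, then $n^{m'}\equiv n^m\pmod{p^{s+1}}$ for all $n$ prime to $p$. By continuity of $\xi$, we have $L_{m'}(f)\ne0$ throughout this smaller class once $s$ is large. Repeat the argument inside it for each of the other elements of $H_k^+$.
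\end{proof}

\subsection{Period polynomials}

Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $U=\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$, and put
\[ W_w=\{P\in V_w : P|(1+S)=P|(1+U+U^2)=0\}. \]
The first condition shows that $W_w=0$ if $w=0$ or $w$ is odd. For each $n\ge1$ there is an integral linear combination $\widetilde T_n$ of integer matrices of determinant $n$, independent of $w$, with the following property \cite{CZ} (see also \cite[\S2]{PZ}). For even $k\ge4$,
\[ W_{k-2}=\bigoplus_{f\in H_k^+}W_f, \]
where $W_f\ne0$ and $\widetilde T_n$ acts on $W_f$ as the scalar $a_n(f)$. Note that $\widetilde T_n\in\cR$ when $p\nmid n$.

Write $V_w(m)$ for the space $V_w$ with the action of $G$ twisted by $\det^m$. The twist does not change the action of $S$ and $U$, and it multiplies that of $\widetilde T_n$ by $n^m$.

\begin{lemma} \label{Interpolation}
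For each $\Z_p$-linear map $\pi:\mathcal O\to\Z_p$ there is $\mu_\pi\in\cR$ such that, for all even $k\ge4$, all $m\ge0$ and all $f\in H_k^+$, the element $\mu_\pi$ acts on $W_f\subset V_{k-2}(m)$ as the scalar
\[ \pi\left(\Omega_p^{k+2m}\right)\Omega_p^{-k-2m}L_m(f). \]
\end{lemma}

\begin{proof}
Fix $B$, and let $\mathcal U$ be the $\Q_p$-span of the series $\sum_{p\nmid n}n^ma_n(g)q^n$, where $g\in M_k$ has rational coefficients and $k,m\le B$. This space is finite-dimensional. So, for $N$ large, the coefficients $a_n$ with $n\le N$ and $p\nmid n$ embed $\mathcal U\cap\Z_p[[q]]$ as a direct summand of a finite free $\Z_p$-module. The functional $\pi\circ\xi$ takes integral values on this lattice. Hence it equals $\sum c_na_n$ there, for some $c_n\in\Z_p$ indexed by the same $n$.

Put $\mu_{\pi,B}=\sum c_n\widetilde T_n$. It acts on $W_f\subset V_{k-2}(m)$ as $\sum c_nn^ma_n(f)$. For $k,m\le B$ this is the required scalar, as we see by writing $f$ in a rational basis and using \eqref{rational}. Since $\cR$ is compact, we can take $\mu_\pi$ to be a limit point of the $\mu_{\pi,B}$ as $B\to\infty$.
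\end{proof}

We can now prove the remaining theorems of the introduction.

\medskip

\noindent\textbf{Theorem~\ref{OnePoint}.}
\textit{Let $\tau$ be a non-elliptic CM point. Then the number of $f\in H_k$ with $f(\tau)=0$ is bounded independently of $k$.}

\begin{proof}
Let $I$ be the right ideal of $\cR$ generated by $1+S$, $1+U+U^2$ and all the $\mu_\pi$. We claim that $I\cap\cR_1\ne0$.

Suppose not. Lemma~\ref{Dichotomy} gives $y\ne0$ with $yI=0$, and by Lemma~\ref{Faithful} we have $V_w|y\ne0$ for some $w$. This space lies in $W_w$, so $k=w+2$ is even and at least $4$. If $m$ is divisible by $(p-1)p^r$, the matrices of $y$ on $V_w$ and on $V_w(m)$ are congruent modulo $p^{r+1}$. Take $r$ so large that $V_w(m)|y\ne0$ for all such $m$, and then choose $m$ by Lemma~\ref{GoodTwist}. Finally, choose $\pi$ with $\pi(\Omega_p^{k+2m})\ne0$.

By Lemma~\ref{Interpolation}, $\mu_\pi$ acts invertibly on $W_w\subset V_w(m)$. But $yI=0$ says that $V_w(m)|y$ is a subspace of $W_w$ killed by $\mu_\pi$. This contradiction proves the claim.

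Now fix $0\ne\delta\in I\cap\cR_1$, and let $k$ be arbitrary. If $f\in H_k$ vanishes at $\tau$, then $L_0(f)=0$. Thus $W_f\subset V_{k-2}$ is killed by the generators of $I$, and hence by $\delta$. The spaces $W_f$ are nonzero and independent, so the number of such $f$ is at most the dimension of the kernel of $\delta$ on $V_{k-2}$. By Proposition~\ref{Kernel}, this is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AlmostAll}]
By Theorem~\ref{FiniteSet}, a form in $H_k$ with a non-elliptic algebraic zero vanishes at one of the finitely many non-elliptic points of $\mathcal S$. We take $C$ to be the sum of the bounds that Theorem~\ref{OnePoint} gives at these points.
\end{proof}

\end{document}
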